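\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} \emph{#2}}

\title{Radial symmetry of ground states\\ for nonlocal and higher order equations\\ with general nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground states of
$$(-\Delta)^s u+\mu u=\big(I_\alpha*F(u)\big)F'(u)\quad\text{in }\R^N,$$
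where $\alpha\in(0,N)$ and $F\in C^1(\R)$ is of Berestycki-Lions type. We prove that they are all radially symmetric, without any sign, parity or H\"older condition on $F'$. The result covers $N\ge2$, $s\in(0,1)$, as well as every $s\ge1$ with $N\ge 2s+1$, and it holds for minimizers with prescribed mass too. The method also applies to systems and to local nonlinearities. In particular, optimizers of higher order Gagliardo-Nirenberg inequalities with $N\geq 2s+1$, and ground states of the biharmonic Schr\"odinger equation with $N\ge5$, are radial for every admissible power.

For $N\ge 3$ the proof uses no rearrangement, maximum principle or reflection. We deform all the spheres around a suitable center by one M\"obius map, and show that the energy is then a superharmonic function on the hyperbolic space.
\end{abstract}

\section{The shape of ground states: symmetry without a maximum principle}

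We consider the fractional Choquard equation
\begin{equation}\label{eq_main}
(-\Delta)^s u+\mu u=\big(I_\alpha*F(u)\big)f(u)\quad\text{in }\R^N,
\end{equation}
where $N\ge 2$, $0<s<\frac N2$, $\mu>0$, $f=F'$, and $I_\alpha$ is the Riesz potential of order $\alpha\in(0,N)$, with Fourier multiplier $|\xi|^{-\alpha}$. For $N=3$, $\alpha=2$ and quadratic $F$ this is the model of the polaron if $s=1$, and of the massless boson star if $s=\frac12$. Gallo's thesis \cite{Gal} contains an account of the physics and a systematic study of \eqref{eq_main} under the following assumptions of Berestycki-Lions type \cite{BL,MS}:
\begin{itemize}
\item[(F1)] $F\in C^1(\R)$ and $F(0)=0$;
\item[(F2)] $|tf(t)|\le C\big(|t|^{\frac{N+\alpha}{N}}+|t|^{\frac{N+\alpha}{N-2s}}\big)$ for all $t\in \R$;
\item[(F3)] $F(t)=o\big(|t|^{\frac{N+\alpha}{N}}\big)$ as $t\to0$, and $F(t)=o\big(|t|^{\frac{N+\alpha}{N-2s}}\big)$ as $|t|\to+\infty$;
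\item[(F4)] $F\not\equiv0$.
\end{itemize}
We write
$$Q_\sigma(v):=\int_{\R^N}|\xi|^{2\sigma}|\widehat v|^2\,d\xi,\qquad \mc D(\rho):=\int_{\R^N}(I_\alpha*\rho)\rho\,dx=Q_{-\alpha/2}(\rho),$$
and we define on $H^s(\R^N)$ the functionals
\begin{gather*}
\mc L(u):=\tfrac12Q_s(u)-\tfrac12\mc D(F(u)),\qquad \mc J_\mu(u):=\mc L(u)+\tfrac\mu2\norm{u}_2^2,\\
\mc P_\mu(u):=\tfrac{N-2s}2Q_s(u)+\tfrac{N\mu}2\norm{u}_2^2-\tfrac{N+\alpha}2\mc D(F(u)).
\end{gather*}
A \emph{Pohozaev minimum}, or \emph{ground state}, is a function which attains
$$p(\mu):=\inf\big\{\mc J_\mu(u)\mid u\in H^s(\R^N)\setminus\{0\},\ \mc P_\mu(u)=0\big\}.$$
It is always a weak solution of \eqref{eq_main}, see Remark \ref{rem_sol}. An \emph{$L^2$-minimum} is a minimizer of $\mc L$ on a sphere $\{\norm u_2^2=m\}$, $m>0$. We ask whether these minima inherit the rotational invariance of the problem.

\medskip

For the local equation $-\Delta u=g(u)$ the answer is complete. Byeon, Jeanjean and Mari\c s \cite{BJM}, building on the reflection method of Lopes \cite{Lop} and Mari\c s \cite{Mar}, proved that the Berestycki-Lions conditions alone force every least energy solution to be radial.

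For \eqref{eq_main} the known results need more. Moroz and Van Schaftingen \cite[Theorem 4]{MS} obtained the symmetry of ground states for $s=1$, when $f$ is odd and has constant sign on $(0,+\infty)$. For $s\in(0,1)$ it is proved in \cite{CG} and \cite[Theorem 4.5.1]{Gal}, when $f$ is locally H\"older continuous, odd or even, and of constant sign on $(0,+\infty)$. These proofs use polarizations, for which $F$ has to be monotone on $(0,+\infty)$. The competing powers $F(t)=|t|^p-|t|^q$ are thus already excluded. For pure powers and $s=1$ much more is known, see the recent works \cite{FLZ,XZZ}.

Lopes and Mari\c s \cite{LM} extended the reflection method to nonlocal energies. This method needs no monotonicity, but it stops at $s=1$ and $\alpha=2$: the Riesz kernel is reflection positive only for $\alpha\le2$, see Frank and Lieb \cite{FL}.

When $s>1$ the question is hard even for a pure power. For the biharmonic equation
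\begin{equation}\label{eq_bih}
\Delta^2u-\beta\Delta u+\mu u=|u|^{p-2}u\quad\text{in }\R^N,
\end{equation}
ground states are radial if $\beta\ge2\sqrt\mu$, in which case \eqref{eq_bih} can be written as a cooperative system \cite{BCSN}. The Fourier rearrangement of Lenzmann and Sok \cite{LS} treats all $\beta\ge0$ and operators of any order, but only when $p$ is an even integer. For $\beta<0$ symmetry may fail, as shown by Lenzmann and Weth \cite{LW}. To our knowledge the problem has remained open for \eqref{eq_main} with $\alpha>2$ and general $F$, and for \eqref{eq_bih} with $0\le\beta<2\sqrt\mu$ and general $p$.

\medskip

Our first result is the counterpart for \eqref{eq_main} of the symmetry theorem in \cite{BJM}.

\begin{Theorem}\label{th_choq}
Let either $N\ge3$ and $0<s\le\frac{N-1}2$, or $N=2$ and $0<s<1$. Let $\alpha\in(0,N)$, $\mu>0$, and assume \textnormal{(F1)-(F2)}. Then every Pohozaev minimum and every $L^2$-minimum is radially symmetric with respect to some point.
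\end{Theorem}

In particular nothing is lost by working with radial functions. Let $p_r(\mu)$ be defined as $p(\mu)$, with $u$ radial.

\begin{Corollary}\label{cor_levels}
In the setting of Theorem \ref{th_choq} assume also \textnormal{(F3)-(F4)}. Then $p(\mu)$ is attained and $p(\mu)=p_r(\mu)$. If $s=1$, every least energy solution of \eqref{eq_main} is radially symmetric with respect to some point.
\end{Corollary}

Hence the radial Mountain Pass solution of \cite[Theorem 4.2.1]{Gal}, which has energy $p_r(\mu)$ by \cite[Proposition 4.3.1]{Gal}, is always a ground state in the whole space.

For $N\ge3$ these statements come from a general principle. Fix $\alpha\in(0,N)$, an integer $d\geq1$, Borel functions $F,G,K:\R^d\to\R$ (possibly zero), and finitely many numbers
$$c_j>0,\qquad 0<s_j\le\tfrac{N-1}2 .$$
Let $\mc X$ be the set of all $v:\R^N\to\R^d$ with components in $\bigcap_j\dot H^{s_j}(\R^N)$, such that $F(v)\in L^{\frac{2N}{N+\alpha}}(\R^N)$ and $G(v),K(v)\in L^1(\R^N)$. Quadratic forms of vector valued functions are summed over the components. With $v^\theta:=v(e^{-\theta}\cdot)$, we set
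$$\mc J(v):=\frac12\sum_jc_jQ_{s_j}(v)-\frac12\mc D(F(v))-\int_{\R^N}G(v),\qquad \mc P(v):=\frac{d}{d\theta}\mc J(v^\theta)\Big|_{\theta=0}.$$

\begin{Theorem}\label{th_gen}
Let $N\ge3$ and $u\in\mc X\setminus\{0\}$. Assume one of the following:
\begin{itemize}
\item[\textnormal{(i)}] $u$ minimizes $\mc J$ on $\{v\in\mc X\setminus\{0\}\mid\mc P(v)=0\}$;
\item[\textnormal{(ii)}] $u$ minimizes $\mc J$ on $\{v\in\mc X\mid\int_{\R^N}K(v)=\lambda\}$, for some $\lambda\ne0$.
\end{itemize}
Then $F(u)$ is radially symmetric with respect to some point. So is $u$, except possibly when $N=3$ and all the $s_j$ equal $1$.
\end{Theorem}

\begin{Corollary}\label{cor_GN}
\begin{itemize}
\item[\textnormal{(i)}] Let $1<s\le\frac{N-1}2$ and $1\le q<p<\frac{2N}{N-2s}$, and let $\frac1p=\vartheta\frac{N-2s}{2N}+\frac{1-\vartheta}q$. Then every real or complex optimizer of
$$\norm u_p\le C\norm{(-\Delta)^{s/2}u}_2^{\vartheta}\,\norm u_q^{1-\vartheta},\qquad u\in\dot H^s(\R^N)\cap L^q(\R^N),$$
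is radially symmetric with respect to some point.
\item[\textnormal{(ii)}] Let $N\ge5$, $\beta\ge0$, $\mu>0$ and $2<p<\frac{2N}{N-4}$. Then the same holds for every ground state of \eqref{eq_bih}, that is, every solution which minimizes $(Q_2(v)+\beta Q_1(v)+\mu\norm v_2^2)/\norm v_p^2$.
\end{itemize}
\end{Corollary}

\begin{Remark}
For integer $s$ the condition $s\le\frac{N-1}2$ is just $N>2s$. We do not treat $s>1$ in dimension $N<2s+1$, where our key inequality can fail (see Remark \ref{rem_bih}). We make no claim on the sign or on the monotonicity of the radial profile.
\end{Remark}

\begin{Remark}
The proof of Theorem \ref{th_gen} compares $u$ only with functions close to it. Thus, if $u\in H^s(\R^N)$ with $s=\max_j s_j$, it is enough that $u$ be a \emph{local} minimizer in $H^s(\R^N)$.
\end{Remark}

We describe the idea. Fix a center and apply the same M\"obius map $\Phi$ of $\Sph$ to every sphere around it. This leaves radial functions unchanged. Up to rotations, the maps $\Phi$ are the points of the hyperbolic space $\mathbb H^N$, and we regard each term of $\mc J(u\circ\Phi)$ as a function on $\mathbb H^N$. The local terms turn out to be harmonic, the kinetic terms superharmonic, and the Riesz energy subharmonic. So a nonradial function can be improved on average. It remains to preserve the constraint to first order, which amounts to $N$ equations. We solve them by choosing the $N$ coordinates of the center.

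Taking the trace of a second variation over the conformal fields of a sphere is an idea of Lawson and Simons \cite{LaSi}, and of Xin \cite{Xin} for harmonic maps. Choosing a center by a topological argument goes back to Weinberger \cite{Wei} and Hersch \cite{Her}. The new points are their use as a symmetry method, and the inequality of Proposition \ref{prop_three}, which gives the sign of the trace for nonlocal and higher order energies. In the plane we use instead the reflection method of \cite{LM}.

Section \ref{sec_three} contains the inequality just mentioned. The conformal deformations are studied in Section \ref{sec_conf}, and the center is found in Section \ref{sec_center}. We prove Theorem \ref{th_gen} and Corollary \ref{cor_GN} in Section \ref{sec_sym}, and Theorem \ref{th_choq} and Corollary \ref{cor_levels} in Section \ref{sec_choq}.

\section{Fractional energies on spherical harmonics}\label{sec_three}

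In Sections \ref{sec_three}--\ref{sec_sym} we assume $N\ge3$ and $|\sigma|<\frac N2$. The space $\dot H^\sigma=\dot H^\sigma(\R^N)$ is the completion of $C_c^\infty(\R^N)$ for the norm $Q_\sigma^{1/2}$, and $Q_\sigma(\cdot,\cdot)$ is its scalar product. We recall that $C_c^\infty(\R^N\setminus\{0\})$ is dense in $\dot H^\sigma$. Moreover $\dot H^\sigma\hookrightarrow L^{\frac{2N}{N-2\sigma}}$ if $\sigma\ge0$, and $L^{\frac{2N}{N-2\sigma}}\hookrightarrow\dot H^\sigma$ if $\sigma\le0$. Constants $C$ may depend on $N$ and $\sigma$.

\subsection{A diagonal representation}

Let $\mc Y_\ell$ be the space of spherical harmonics of degree $\ell$, let $\Pi_\ell$ be the orthogonal projection onto it, and put
$$\lambda_\ell:=\ell(\ell+N-2),\qquad z_\ell:=\ell+\tfrac{N-2}2 .$$
The spherical Laplacian $\Delta_S$ equals $-\lambda_\ell$ on $\mc Y_\ell$. For $v\in C_c^\infty(\R^N\setminus\{0\})$ and $\tau\in\R$ set
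$$\tilde v_\ell(\tau):=\frac1{\sqrt{2\pi}}\int_0^\infty r^{\frac N2-\sigma-i\tau}\,\Pi_\ell\big(v(r\,\cdot)\big)\frac{dr}r\in\mc Y_\ell .$$
We use the classical formula
\begin{equation}\label{eq_mellin}
Q_\sigma(v)=\sum_{\ell\ge0}\int_\R A_\sigma(z_\ell)\norm{\tilde v_\ell(\tau)}^2_{L^2(\Sph)}d\tau,\qquad
A_\sigma(z):=4^\sigma\left|\frac{\Gamma\big(\frac{z+1+\sigma+i\tau}2\big)}{\Gamma\big(\frac{z+1-\sigma+i\tau}2\big)}\right|^2,
\end{equation}
where the dependence of $A_\sigma$ on $\tau$ is understood. See \cite{Yaf}; it follows from the Mellin-Plancherel identity and from the Fourier transform of $|x|^{-\frac N2+\sigma+i\tau}Y(x/|x|)$, $Y\in\mc Y_\ell$, computed in \cite[Chapter IV, Theorem 4.1]{SW}. By density \eqref{eq_mellin} extends to $\dot H^\sigma$, and $v$ is radial if and only if $\tilde v_\ell=0$ for all $\ell\ge1$.

For $z\ge\frac N2$ let
$$R_\sigma(z):=\frac{A_\sigma(z)}{A_\sigma(z-1)} .$$
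By the definition and by $\Gamma(x+1)=x\Gamma(x)$,
\begin{equation}\label{eq_rec}
R_{-\sigma}(z)=\frac1{R_\sigma(z)},\qquad R_\sigma(z)R_\sigma(z+1)=\frac{(z+\sigma)^2+\tau^2}{(z-\sigma)^2+\tau^2}.
\end{equation}

\begin{Lemma}\label{lem_R}
Let $z\ge\frac N2$ and $y:=z-\frac12$. Uniformly in $\tau\in\R$ we have
\begin{equation}\label{eq_Rbounds}
|\log R_\sigma(z)|\le\frac Cz,\qquad|\log R_\sigma(z+1)-\log R_\sigma(z)|\le\frac C{z^2}.
\end{equation}
Moreover, if $\sigma>0$,
\begin{equation}\label{eq_Rlow}
R_\sigma(z)^2\ge\frac{(y+\sigma)^2+\tau^2+\frac14}{(y-\sigma)^2+\tau^2+\frac14}.
\end{equation}
\end{Lemma}

\begin{proof}
The function $\psi=\Gamma'/\Gamma$ satisfies
$$\psi\big(\tfrac{x+1}2\big)-\psi\big(\tfrac x2\big)=\int_0^\infty\frac{e^{-(x-\frac12)t}}{\cosh(t/2)}\,dt\quad\text{for }\Re x>0.$$
Differentiating $\log R_\sigma(z)$ with respect to $\sigma$, and using $R_0=1$, we find
$$\log R_\sigma(z)=\int_{y-\sigma}^{y+\sigma}S(\eta)\,d\eta,\qquad S(\eta):=\int_0^\infty\frac{e^{-\eta t}\cos(\tau t)}{\cosh(t/2)}\,dt .$$
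In this integral $\eta+\frac12\ge z-|\sigma|\ge z/C$. Since $|S(\eta)|\le2(\eta+\frac12)^{-1}$ and $|S'(\eta)|\le2(\eta+\frac12)^{-2}$, we get \eqref{eq_Rbounds}.

The function $1/\cosh(t/2)$ is the characteristic function of the probability density $1/\cosh(\pi\zeta)$, which has mean $0$ and variance $\frac14$. For $\eta>0$, Jensen's inequality then gives
$$S(\eta)=\int_\R\frac{\eta}{\eta^2+(\tau+\zeta)^2}\frac{d\zeta}{\cosh(\pi\zeta)}\ge\frac\eta{\eta^2+\tau^2+\frac14}.$$
For $|\eta|<\frac12$ we also have
$$S(\eta)+S(-\eta)=\Re\int_\R\frac{e^{(\eta+i\tau)t}}{\cosh(t/2)}\,dt=\Re\frac{2\pi}{\cos(\pi(\eta+i\tau))}>0 .$$
Let $\sigma>0$. If $y<\sigma$, then $\sigma-y<\frac12$, and the integral of $S$ over $(y-\sigma,\sigma-y)$ is positive. In any case
$$\log R_\sigma(z)\ge\int_{|y-\sigma|}^{y+\sigma}\frac{\eta\,d\eta}{\eta^2+\tau^2+\frac14},$$
which is \eqref{eq_Rlow}.
\end{proof}

\subsection{A three-point inequality}

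For $\ell\ge1$ we introduce the weights
$$a_\ell:=\frac{\ell+N-2}{2z_\ell},\qquad b_\ell:=\frac{\ell}{2z_\ell},\qquad a_\ell+b_\ell=1,$$
and the quantity
$$\delta_\sigma(\ell,\tau):=a_\ell A_\sigma(z_\ell-1)+b_\ell A_\sigma(z_\ell+1)-A_\sigma(z_\ell).$$
With $z=z_\ell$, the estimates \eqref{eq_Rbounds} give
$$\frac{\delta_\sigma(\ell,\tau)}{A_\sigma(z)}=-a_\ell\log R_\sigma(z)+b_\ell\log R_\sigma(z+1)+O(z^{-2})=O(z^{-2}),$$
because $a_\ell-b_\ell=O(z^{-1})$. Therefore
\begin{equation}\label{eq_E}
E_\sigma(v):=\sum_{\ell\ge1}\lambda_\ell\int_\R\delta_\sigma(\ell,\tau)\norm{\tilde v_\ell(\tau)}^2_{L^2(\Sph)}d\tau
\end{equation}
is a bounded quadratic form on $\dot H^\sigma$. We now determine its sign.

\begin{Proposition}\label{prop_three}
Let $\ell\ge1$ and $\tau\in\R$.
\begin{itemize}
\item[\textnormal{(i)}] If $-\frac N2<\sigma<0$, then $\delta_\sigma(\ell,\tau)>0$.
\item[\textnormal{(ii)}] If $0<\sigma\le\frac{N-1}2$ and $\sigma\ne1$, then $\delta_\sigma(\ell,\tau)<0$.
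\item[\textnormal{(iii)}] $\delta_1(\ell,\tau)=3-N$.
\end{itemize}
\end{Proposition}

\begin{proof}
Since $A_1(z)=z^2+\tau^2$, point (iii) is a direct computation. Write $z=z_\ell$ and $y=z-\frac12$. As $N\ge3$, we have $1\le\ell\le y$. Set
$$D:=(z-\sigma)^2+\tau^2,\qquad W_\sigma(z):=DR_\sigma(z)=4\left|\frac{\Gamma\big(\frac{z+1+\sigma+i\tau}2\big)\Gamma\big(\frac{z+2-\sigma+i\tau}2\big)}{\Gamma\big(\frac{z+\sigma+i\tau}2\big)\Gamma\big(\frac{z+1-\sigma+i\tau}2\big)}\right|^2 .$$
By \eqref{eq_rec}, $A_\sigma(z+1)=(1+4z\sigma/D)A_\sigma(z-1)$. Hence
\begin{equation}\label{eq_delta}
\frac{\delta_\sigma(\ell,\tau)}{A_\sigma(z-1)}=1+\frac{2\ell\sigma}D-R_\sigma(z)=\frac{D+2\ell\sigma-W_\sigma(z)}D .
\end{equation}

\step{1}{The case $\sigma<0$.} Let $\gamma:=-\sigma$. By \eqref{eq_rec}, \eqref{eq_Rlow} and $\sqrt{1-t}\le1-\frac t2$,
$$R_\sigma(z)\le\Big(1-\frac{4y\gamma}{(y+\gamma)^2+\tau^2+\frac14}\Big)^{1/2}\le1-\frac{2y\gamma}{(y+\gamma)^2+\tau^2+\frac14}<1-\frac{2\ell\gamma}{(z+\gamma)^2+\tau^2}.$$
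By \eqref{eq_delta} this proves (i).

\step{2}{The case $0<\sigma<1$.} It suffices to show that
\begin{equation}\label{eq_W1}
W_\sigma(z)>D+2y\sigma=z^2+\tau^2-\sigma(1-\sigma).
\end{equation}
Both sides are unchanged when $\sigma$ is replaced by $1-\sigma$, so we may assume $\sigma\le\frac12$. Then $y-\sigma\ge y\sigma$. The number $D':=(y-\sigma)^2+\tau^2+\frac14$ equals $D-(y-\sigma)$, and thus
$$\frac1{D'}=\frac1D+\frac{y-\sigma}{DD'}>\frac1D+\frac{y\sigma}{D^2}.$$
By \eqref{eq_Rlow} we obtain $R_\sigma(z)^2\ge1+\frac{4y\sigma}{D'}>\big(1+\frac{2y\sigma}D\big)^2$, that is \eqref{eq_W1}.

\step{3}{The case $1<\sigma\le\frac{N-1}2$.} Now $\ell\le z-\sigma+\frac12$. Setting $\kappa:=\sigma(\sigma-1)>0$, we get
$$D+2\ell\sigma\le w(z):=z^2+\tau^2-\kappa .$$
We prove that $W_\sigma(z)>w(z)$ for every real $z\ge\frac N2$. On this half-line $w$ is positive and increasing. By \eqref{eq_rec} and an expansion of the products,
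$$W_\sigma(z)W_\sigma(z+1)=\big((z+1-\sigma)^2+\tau^2\big)\big((z+\sigma)^2+\tau^2\big)=w(z)w(z+1)+\kappa(4\tau^2+1).$$
So $\epsilon(z):=\log\big(W_\sigma(z)/w(z)\big)$ satisfies
$$\epsilon(z)+\epsilon(z+1)=\log\Big(1+\frac{\kappa(4\tau^2+1)}{w(z)w(z+1)}\Big).$$
The right-hand side is strictly decreasing in $z$, whence $\epsilon(z)>\epsilon(z+2)$. On the other hand $\epsilon(z)\to0$ as $z\to+\infty$, by \eqref{eq_Rbounds}. It follows that $\epsilon(z)>0$, and (ii) is proved.
\end{proof}

\begin{Remark}\label{rem_bih}
For the bilaplacian the expression is explicit:
$$\delta_2(\ell,\tau)=-2(N-3)\tau^2-2(N-5)z_\ell^2-1 .$$
This polynomial is negative for all $\ell\ge1$ and $\tau\in\R$ exactly when $N\ge5$.
\end{Remark}

\section{Conformal deformations: a superharmonic energy}\label{sec_conf}

For $h\in\R^N$ consider the vector field
$$X_h(x):=|x|\,h-\frac{h\cdot x}{|x|}\,x ,$$
and let $\Phi_h$ be the time-one map of its flow, so that $t\mapsto\Phi_{th}$ is the flow itself. The field is tangent to the spheres centered at the origin. In polar coordinates $x=r\omega$ it acts on functions by
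$$X_hv=\nabla_S(h\cdot\omega)\cdot\nabla_Sv ,$$
where $\nabla_S$ is the gradient on $\Sph$. Hence $\Phi_h(r\omega)=r\Phi_h(\omega)$, and on $\Sph$ the map $\Phi_h$ is a M\"obius transformation.

We extend every orientation preserving M\"obius map of $\Sph$ to $\R^N$ in this homogeneous way, and we call $\mathbb G$ the resulting group. We need the following standard facts (see \cite{Hel}). The quotient $\mathbb G/SO(N)$ is the hyperbolic space $\mathbb H^N$. If $\Phi\in\mathbb G$ and $h_1,\dots,h_N$ is an orthonormal basis of $\R^N$, then the curves $t\mapsto\Phi\circ\Phi_{th_k}$ project to unit speed geodesics which are mutually orthogonal at $t=0$. In particular $h\mapsto\Phi_h$ gives normal coordinates on $\mathbb H^N$.

We denote by $\Av_t$ the mean value over $\{h\in\R^N\mid|h|=t\}$. We begin with local functionals.

\begin{Lemma}\label{lem_local}
Let $w\in L^1(\R^N)$. Then
$$\int_{\R^N}w\circ\Phi_h=\int_{\R^N}w+(N-1)\,h\cdot\int_{\R^N}w(x)\frac x{|x|}\,dx+O(|h|^2)\quad\text{as }h\to0,$$
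and $\Av_t\int_{\R^N}w\circ\Phi_h=\int_{\R^N}w$ for every $t>0$.
\end{Lemma}

\begin{proof}
We have $\int w\circ\Phi_h=\int w(x)\,j(h,x/|x|)\,dx$, where $j(h,\cdot)$ is the Jacobian of $\Phi_{-h}$ on $\Sph$. The function $j$ is smooth. Since $\Delta_S(h\cdot\omega)=-(N-1)h\cdot\omega$, it equals $1+(N-1)h\cdot\omega+O(|h|^2)$. By rotational invariance $\Av_tj(\cdot,\omega)$ does not depend on $\omega$. Its mean over $\omega\in\Sph$ is $1$, so it is identically $1$.
\end{proof}

We pass to the nonlocal terms. No regularity beyond $v\in\dot H^\sigma$ is required, and this is what allows rough nonlinearities.

\begin{Proposition}\label{prop_var}
Composition with $\Phi_h$ is bounded on $\dot H^\sigma$, and $h\mapsto v\circ\Phi_h$ is continuous for each $v\in\dot H^\sigma$. There is a bounded quadratic form $B_\sigma:\dot H^\sigma\to\R^N$ such that, for each $v\in\dot H^\sigma$,
\begin{align}
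Q_\sigma(v\circ\Phi_h)&=Q_\sigma(v)+h\cdot B_\sigma(v)+o(|h|)&&\text{as }h\to0,\label{eq_first}\\
\Av_tQ_\sigma(v\circ\Phi_h)&=Q_\sigma(v)+\frac{t^2}NE_\sigma(v)+o(t^2)&&\text{as }t\to0.\label{eq_second}
\end{align}
For $v\in C_c^\infty(\R^N\setminus\{0\})$ we have $h\cdot B_\sigma(v)=2Q_\sigma(v,X_hv)$.
\end{Proposition}

\begin{proof}
We write $A_\ell:=A_\sigma(z_\ell)$, and $\langle\cdot,\cdot\rangle$, $\norm\cdot$ for the product and the norm of $L^2(\Sph)$.

\step{1}{Action on spherical harmonics.} Let $Y\in\mc Y_\ell$, and recall that $(h\cdot\omega)Y\in\mc Y_{\ell-1}\oplus\mc Y_{\ell+1}$. From
$$2X_hY=\Delta_S\big((h\cdot\omega)Y\big)+(\lambda_\ell+N-1)(h\cdot\omega)Y$$
we obtain
\begin{equation}\label{eq_X}
X_hY=-\ell\,\Pi_{\ell+1}\big((h\cdot\omega)Y\big)+(\ell+N-2)\,\Pi_{\ell-1}\big((h\cdot\omega)Y\big).
\end{equation}
Let $h_1,\dots,h_N$ be the standard basis and $X_k:=X_{h_k}$. Then $X_kY$ is the $k$-th component of $\nabla_SY$, so that
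$$\sum_k\omega_kX_k=0,\qquad\sum_kX_k^2=\Delta_S .$$
Put $n_\pm:=\sum_k\norm{\Pi_{\ell\pm1}(\omega_kY)}^2$. Clearly $n_++n_-=\norm Y^2$. By \eqref{eq_X}, the identity $\sum_k\langle X_kY,\omega_kY\rangle=0$ reads $\ell n_+=(\ell+N-2)n_-$. For $\ell\ge1$ this gives $n_+=a_\ell\norm Y^2$ and $n_-=b_\ell\norm Y^2$, and consequently
\begin{equation}\label{eq_norms}
\sum_k\norm{\Pi_{\ell-1}X_kY}^2=\lambda_\ell a_\ell\norm Y^2,\qquad\sum_k\norm{\Pi_{\ell+1}X_kY}^2=\lambda_\ell b_\ell\norm Y^2 .
\end{equation}
If $Y'\in\mc Y_{\ell+2}$, then
\begin{equation}\label{eq_cross}
\sum_k\big\langle\Pi_{\ell+1}(\omega_kY),\Pi_{\ell+1}(\omega_kY')\big\rangle=\sum_k\langle\omega_kY,\omega_kY'\rangle=\langle Y,Y'\rangle=0 .
\end{equation}

\step{2}{First variation.} Let $v\in C_c^\infty(\R^N\setminus\{0\})$. Since $X_h$ acts only on $\omega$, formulas \eqref{eq_mellin} and \eqref{eq_X} give
$$h\cdot B_\sigma(v):=2Q_\sigma(v,X_hv)=2\sum_{\ell\ge0}\int_\R\big[(\ell+N-1)A_\ell-\ell A_{\ell+1}\big]\Re\big\langle(h\cdot\omega)\tilde v_\ell,\tilde v_{\ell+1}\big\rangle\,d\tau .$$
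By \eqref{eq_Rbounds} the modulus of the bracket is at most $C\sqrt{A_\ell A_{\ell+1}}$. Thus $|B_\sigma(v)|\le CQ_\sigma(v)$, and $B_\sigma$ extends to $\dot H^\sigma$. Differentiation along the flow yields
\begin{equation}\label{eq_flow}
Q_\sigma(v\circ\Phi_h)-Q_\sigma(v)=\int_0^1h\cdot B_\sigma(v\circ\Phi_{th})\,dt ,
\end{equation}
and Gronwall's lemma gives $Q_\sigma(v\circ\Phi_h)\le e^{C|h|}Q_\sigma(v)$. By density, composition with $\Phi_h$ extends to a bounded operator on $\dot H^\sigma$, strongly continuous in $h$. For functions which also lie in $L^{\frac{2N}{N-2\sigma}}$ it is the usual composition. Finally \eqref{eq_flow} holds for all $v\in\dot H^\sigma$, and it implies \eqref{eq_first}.

\step{3}{The hyperbolic Laplacian.} Let again $v\in C_c^\infty(\R^N\setminus\{0\})$. By \eqref{eq_norms} and \eqref{eq_cross},
$$\sum_kQ_\sigma(X_kv)=\sum_{\ell\ge1}\lambda_\ell\int_\R(a_\ell A_{\ell-1}+b_\ell A_{\ell+1})\norm{\tilde v_\ell}^2d\tau .$$
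Therefore
$$\sum_k\frac{d^2}{dt^2}Q_\sigma(v\circ\Phi_{th_k})\Big|_{t=0}=2\sum_kQ_\sigma(X_kv)+2Q_\sigma(v,\Delta_Sv)=2E_\sigma(v).$$
Since $Q_\sigma$ is rotation invariant, $\Phi\mapsto Q_\sigma(v\circ\Phi)$ defines a smooth function on $\mathbb H^N$. Applying the last identity to $v\circ\Phi$, we see that its Laplacian is $2E_\sigma(v\circ\Phi)$. The divergence theorem on geodesic balls then gives
$$\Av_tQ_\sigma(v\circ\Phi_h)-Q_\sigma(v)=2\int_0^t\int_0^r\Big(\frac{\sinh\varrho}{\sinh r}\Big)^{N-1}\Av_\varrho E_\sigma(v\circ\Phi_h)\,d\varrho\,dr .$$
Both sides are continuous in $v\in\dot H^\sigma$, so the formula holds on the whole space. As $E_\sigma(v\circ\Phi_h)\to E_\sigma(v)$ when $h\to0$, we obtain \eqref{eq_second}.
\end{proof}

\section{A conformal center of mass}\label{sec_center}

The first order terms in Lemma \ref{lem_local} and in \eqref{eq_first} depend on the position of the origin. We show that a translation makes them vanish.

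\begin{Lemma}\label{lem_center}
\begin{itemize}
\item[\textnormal{(i)}] Let $w_i\in\dot H^{\sigma_i}$ be finitely many functions, not all zero, with $-\frac N2<\sigma_i\le\frac{N-1}2$, and let $\beta_i>0$. Then there is $x_0\in\R^N$ such that
$$\sum_i\beta_iB_{\sigma_i}\big(w_i(\cdot+x_0)\big)=0 .$$
\item[\textnormal{(ii)}] Let $w\in L^1(\R^N)$ with $\int_{\R^N}w\ne0$. Then there is $x_0\in\R^N$ such that
$$\int_{\R^N}w(x+x_0)\frac x{|x|}\,dx=0 .$$
\end{itemize}
\end{Lemma}

\begin{proof}
In both cases the left-hand side is a continuous map $\Lambda:\R^N\to\R^N$ of $x_0$. By Brouwer's theorem it is enough to show that, for $R$ large, $\nu\cdot\Lambda(R\nu)$ has the same strict sign for all $\nu\in\Sph$. In case (ii) this quantity tends to $-\int w$, uniformly in $\nu$.

For (i), write $x^\perp:=x-(x\cdot\nu)\nu$. We have
$$X_\nu(x-R\nu)=\frac{|x^\perp|^2}{|x-R\nu|}\,\nu+\frac{R-x\cdot\nu}{|x-R\nu|}\,x^\perp\longrightarrow x^\perp\quad\text{as }R\to+\infty,$$
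in $C^\infty_{loc}(\R^N)$ and uniformly in $\nu$. Hence, for $v\in C_c^\infty(\R^N)$,
$$\nu\cdot B_\sigma\big(v(\cdot+R\nu)\big)\longrightarrow2Q_\sigma(v,x^\perp\cdot\nabla v)=-\int_{\R^N}\Big(N-1-2\sigma\frac{|\xi^\perp|^2}{|\xi|^2}\Big)|\xi|^{2\sigma}|\widehat v|^2\,d\xi .$$
The last equality follows by differentiating $Q_\sigma\big(v((x\cdot\nu)\nu+e^tx^\perp)\big)$ at $t=0$ in Fourier variables. Since $B_\sigma$ is bounded and translations are isometries, the convergence to the last expression extends to every $v\in\dot H^\sigma$, again uniformly in $\nu$. If $2\sigma\le N-1$, the factor in parentheses is positive almost everywhere. So for $v\ne0$ the limit is a negative continuous function of $\nu$, and the claim follows.
\end{proof}

\section{Radial symmetry by averaging}\label{sec_sym}

We work in the setting of Theorem \ref{th_gen}. The fibers of $\mc J$ are
\begin{equation}\label{eq_fiber}
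\mc J(v^\theta)=\frac12\sum_jc_je^{(N-2s_j)\theta}Q_{s_j}(v)-\frac12e^{(N+\alpha)\theta}\mc D(F(v))-e^{N\theta}\int_{\R^N}G(v).
\end{equation}
We call $Q_{s_j}(v)$, $\mc D(F(v))$ and $\int G(v)$ the \emph{coefficients} of $v$. The local term is absent from
$$\mc H(v):=N\mc J(v)-\mc P(v)=\sum_js_jc_jQ_{s_j}(v)+\frac\alpha2\mc D(F(v)).$$

\begin{Lemma}\label{lem_fiber}
Let $u$ be as in Theorem \ref{th_gen} \textnormal{(i)}. Then there is $C>0$ such that
$$\mc J(v)\ge\mc J(u)-C\,\mc P(v)^2$$
for all $v\in\mc X$ whose coefficients are close enough to those of $u$.
\end{Lemma}

\begin{proof}
Let $\varphi_v(\theta):=\mc J(v^\theta)$, so that $\varphi_v'(\theta)=\mc P(v^\theta)$. We have $\varphi_u'(0)=0$ and
$$\varphi_u''(0)=-\frac d{d\theta}\mc H(u^\theta)\Big|_{\theta=0}<0 .$$
By \eqref{eq_fiber} there are $c,\theta_0>0$ such that, for $v$ as in the statement, $\varphi_v''\le-c$ on $[-\theta_0,\theta_0]$ and $\varphi_v'$ vanishes at some $\theta_v$ in this interval. Then $v^{\theta_v}$ is a competitor for $u$, and
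$$\mc J(u)\le\varphi_v(\theta_v)\le\varphi_v(0)+\frac{\varphi_v'(0)^2}{2c}.\qedhere$$
\end{proof}

\begin{Remark}\label{rem_sol}
Lemma \ref{lem_fiber} only uses $N>2s_j$. Under (F1)-(F2) the functionals $\mc J_\mu$ and $\mc P_\mu$ are of class $C^1$ on $H^s(\R^N)$. If $u$ is a Pohozaev minimum and $\phi\in H^s(\R^N)$, the lemma gives $\mc J_\mu(u+t\phi)\ge\mc J_\mu(u)-Ct^2$ for small $t$. Hence $\mc J_\mu'(u)=0$.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{th_gen}]
The problem is invariant under translations, and we will fix the origin below. Set $u_h:=u\circ\Phi_h$. Then $u_h\in\mc X$, and $F(u_h)=F(u)\circ\Phi_h$. By Lemma \ref{lem_local} and Proposition \ref{prop_var} the coefficients of $u_h$ are differentiable at $h=0$, and
\begin{equation}\label{eq_avJ}
\Av_t\mc J(u_h)=\mc J(u)+\frac{t^2}{2N}\Big[\sum_jc_jE_{s_j}(u)-E_{-\alpha/2}(F(u))\Big]+o(t^2).
\end{equation}
In the first two steps we choose the origin so that
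\begin{equation}\label{eq_goal}
\Av_t\mc J(u_h)\ge\mc J(u)+o(t^2).
\end{equation}

\step{1}{Pohozaev minima.} In case (i) we apply Lemma \ref{lem_center} (i) to the terms of $\mc H(u)$. After a translation, \eqref{eq_first} gives $\mc H(u_h)=\mc H(u)+o(|h|)$. Since $\mc P(u_h)=O(|h|)$, Lemma \ref{lem_fiber} yields $\mc J(u_h)\ge\mc J(u)-C|h|^2$. So the differential of $h\mapsto\mc J(u_h)$ vanishes at $h=0$, and
$$\mc P(u_h)=N\big(\mc J(u_h)-\mc J(u)\big)-\big(\mc H(u_h)-\mc H(u)\big)=o(|h|).$$
Using Lemma \ref{lem_fiber} once more we get $\mc J(u_h)\ge\mc J(u)+o(|h|^2)$, and \eqref{eq_goal} follows.

\step{2}{Constrained minima.} In case (ii) we apply Lemma \ref{lem_center} (ii) to $K(u)$. After a translation, Lemma \ref{lem_local} gives
$$k(h):=\int_{\R^N}K(u_h)-\lambda=O(|h|^2),\qquad\Av_tk=0 .$$
Let $\theta_h:=-\frac1N\log\big(1+\frac{k(h)}\lambda\big)$. The function $(u_h)^{\theta_h}$ satisfies the constraint, and thus
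$$\mc J(u)\le\mc J(u_h)+\theta_h\mc P(u_h)+O(\theta_h^2)=\mc J(u_h)-\frac{\mc P(u)}{N\lambda}k(h)+o(|h|^2).$$
Averaging over $|h|=t$ we obtain \eqref{eq_goal}.

\step{3}{Conclusion.} By \eqref{eq_avJ} and \eqref{eq_goal},
$$\sum_jc_jE_{s_j}(u)\ge E_{-\alpha/2}(F(u)).$$
By \eqref{eq_E} and Proposition \ref{prop_three}, each term on the left is nonpositive, while the right-hand side is nonnegative. Hence they all vanish. Since $\delta_{-\alpha/2}>0$, the function $F(u)$ has no component of degree $\ell\ge1$, so it is radial. Unless $N=3$ and all the $s_j$ equal $1$, we have $\delta_{s_j}<0$ for some $j$, and then $u$ is radial as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_GN}]
(i) Let $u$ be an optimizer, seen as a map into $\R$ or $\R^2$. If $\norm v_p=\norm u_p$, then the inequality $t\ge1+\log t$ and the optimality of $u$ give
$$\frac\vartheta2\frac{Q_s(v)}{Q_s(u)}+\frac{1-\vartheta}q\frac{\norm v_q^q}{\norm u_q^q}\ge\frac\vartheta2+\frac{1-\vartheta}q ,$$
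with equality for $v=u$. So Theorem \ref{th_gen} (ii) applies with $F=0$, $G(t)=-c|t|^q$ for some $c>0$, and $K(t)=|t|^p$.

(ii) We apply Theorem \ref{th_gen} (ii) with $F=0$, $G(t)=-\frac\mu2|t|^2$, $K(t)=|t|^p$, $s_1=2$ and, if $\beta>0$, $s_2=1$.
\end{proof}

\section{Back to the Choquard equation}\label{sec_choq}

Throughout this section $u$ is real valued, $N>2s$, and (F1)-(F2) hold.

\subsection{Pohozaev energy levels}

Set
$$\mc K(v):=\mc J_\mu(v)-\frac{\mc P_\mu(v)}{N+\alpha}=\frac{\alpha+2s}{2(N+\alpha)}Q_s(v)+\frac{\alpha\mu}{2(N+\alpha)}\norm v_2^2 .$$
If $v\ne0$ and $\mc P_\mu(v)<0$, then $\mc P_\mu(v^\theta)=0$ for some $\theta<0$. Since $\theta\mapsto\mc K(v^\theta)$ is strictly increasing, we have
\begin{equation}\label{eq_K}
v\ne0,\ \mc P_\mu(v)\le0\implies\mc K(v)\ge p(\mu),\quad\text{with strict inequality if }\mc P_\mu(v)<0 .
\end{equation}
The next result follows from a standard compactness argument, which we include for completeness. For $s=1$ see \cite{MS}.

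\begin{Proposition}\label{prop_exist}
Assume \textnormal{(F1)--(F4)}. Then $p(\mu)$ is attained.
\end{Proposition}

\begin{proof}
By (F4) there is $v\in C_c^\infty(\R^N)$ with $\mc D(F(v))>0$, and a dilation of $v$ lies on the Pohozaev set. Let $(u_n)_n$ be a minimizing sequence. It is bounded in $H^s(\R^N)$, because $\mc J_\mu(u_n)=\mc K(u_n)$. With $r:=\frac{2N}{N+\alpha}$, the Hardy-Littlewood-Sobolev inequality and (F2) give
$$\norm{u_n}_{H^s}\le C\norm{F(u_n)}_r\le C'\Big(\norm{u_n}_{H^s}^{\frac{N+\alpha}N}+\norm{u_n}_{H^s}^{\frac{N+\alpha}{N-2s}}\Big).$$
Hence $\norm{F(u_n)}_r$ is bounded away from zero. By (F3) the same is true for $\norm{u_n}_q$, where $q\in(2,\frac{2N}{N-2s})$ is fixed. By Lions' lemma \cite{Lio}, up to translations and to a subsequence, $u_n\to u\ne0$ weakly in $H^s(\R^N)$ and almost everywhere.

Let $v_n:=u_n-u$. By (F2) and the Brezis-Lieb lemma \cite{BrL}, $F(u_n)-F(v_n)\to F(u)$ in $L^r(\R^N)$, while $F(v_n)\rightharpoonup0$ in $L^r(\R^N)$. It follows that
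$$\mc P_\mu(u)+\mc P_\mu(v_n)\to0,\qquad\mc K(u)+\mc K(v_n)\to p(\mu).$$
If $\mc P_\mu(u)>0$, then $\mc K(v_n)\ge p(\mu)$ for large $n$ by \eqref{eq_K}, which contradicts $\mc K(u)>0$. So $\mc P_\mu(u)\le0$ and $\mc K(u)\le p(\mu)$. By \eqref{eq_K}, $u$ is a Pohozaev minimum.
\end{proof}

\subsection{The Laplacian in dimension three}

When $N=3$ and $s=1$, Theorem \ref{th_gen} only gives the symmetry of $F(u)$. The equation does the rest.

\begin{Lemma}\label{lem_three}
Let $s=1$, $N\ge3$, and let $u\in H^1(\R^N)$ be a weak solution of \eqref{eq_main} for some $\mu\in\R$. If $F(u)$ is radial, then $u$ is radial.
\end{Lemma}

\begin{proof}
For almost every $r>0$, the function $u(r\,\cdot)$ belongs to $H^1(\Sph)$ and $F(u(r\,\cdot))$ is constant. Since $\Sph$ is connected, the essential range of $u(r\,\cdot)$ is a closed interval, and $F$ is constant on it. Either this interval is a point, or $f$ vanishes on it. In both cases $f(u(r\,\cdot))$ is constant. So the right-hand side of \eqref{eq_main} is radial. For any rotation $O$, the function $w:=u-u\circ O$ then satisfies $(|\xi|^2+\mu)\widehat w=0$, whence $w=0$.
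\end{proof}

\subsection{The planar case by reflections}

If $N=2$ then $\alpha<2$, and the reflection method of \cite{LM} is available.

\begin{Proposition}\label{prop_plane}
Let $N=2$ and $s\in(0,1)$. Then every Pohozaev minimum and every $L^2$-minimum is radially symmetric with respect to some point.
\end{Proposition}

\begin{proof}
Let $u$ be such a minimum, and let $U$ be its $s$-harmonic extension \cite{CS}. It is real analytic in the upper half-space. Among the functions with trace $u$ it is the only minimizer of the weighted Dirichlet energy, which we normalize so that the minimum is $Q_s(u)$.

Fix a direction $\nu$ and a line $\{x\cdot\nu=t\}$. Let $u^\pm$ be the functions which are even with respect to this line and agree with $u$ on $\{\pm(x\cdot\nu-t)>0\}$. Define $U^\pm$ in the same way, and let $T^\pm$ be their energies. Then
$$Q_s(u^\pm)\le T^\pm,\qquad T^++T^-=2Q_s(u),\qquad\norm{u^+}_2^2+\norm{u^-}_2^2=2\norm u_2^2 .$$
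If $Q_s(u^+)=T^+$, then $U^+$ is the extension of $u^+$. In this case $U^+=U$ by analyticity, and $u$ is symmetric with respect to the line. The same holds for $u^-$. Finally, the reflection positivity of $I_\alpha$ for $\alpha\le2$ \cite{FL} gives
$$\mc D(F(u^+))+\mc D(F(u^-))\ge2\mc D(F(u)).$$
Let $\mc K^\pm$, $\mc P^\pm$, $\mc L^\pm$ be the values of $\mc K$, $\mc P_\mu$, $\mc L$ at $u^\pm$, computed with $T^\pm$ in place of $Q_s(u^\pm)$.

Let $u$ be a Pohozaev minimum. By continuity we can choose $t$ so that $\mc K^+=\mc K^-=p(\mu)$. Since $\mc P^++\mc P^-\le0$, we may assume $\mc P^+\le0$. Together with $\mc K^+>0$ this gives $\mc D(F(u^+))>0$. So $u^+\ne0$ and $\mc P_\mu(u^+)\le0$. By \eqref{eq_K} we get $\mc K(u^+)\ge\mc K^+$, that is $Q_s(u^+)=T^+$.

Let $u$ be an $L^2$-minimum. We choose $t$ so that $\norm{u^\pm}_2=\norm u_2$. Then $\mc L^\pm\ge\mc L(u^\pm)\ge\mc L(u)$ and $\mc L^++\mc L^-\le2\mc L(u)$, so again $Q_s(u^+)=T^+$.

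In both cases $u$ has a line of symmetry in every direction. Two orthogonal ones meet at a point $x_0$, which is a center of symmetry for $u$. A line of symmetry missing $x_0$ would produce a second center, and so a period of $u$. This is impossible in $L^2(\R^2)\setminus\{0\}$. Hence all these lines contain $x_0$, and $u$ is radial with respect to $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_choq}]
The case $N=2$ is Proposition \ref{prop_plane}. Let $N\ge3$. For Pohozaev minima we use Theorem \ref{th_gen} (i) with $G(t)=-\frac\mu2t^2$ and $K=0$. For $L^2$-minima we use Theorem \ref{th_gen} (ii) with $G=0$ and $K(t)=t^2$. In both cases $\mc X=H^s(\R^N)$ by (F2), and the claim follows unless $N=3$ and $s=1$. In this last case $F(u)$ is radial up to a translation. Moreover $u$ solves \eqref{eq_main} for some $\mu\in\R$, by Remark \ref{rem_sol} or by the Lagrange multiplier rule. We conclude by Lemma \ref{lem_three}.
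\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_levels}]
By Proposition \ref{prop_exist} and Theorem \ref{th_choq}, $p(\mu)$ is attained by a radial function, so $p(\mu)=p_r(\mu)$. If $s=1$, every weak solution of \eqref{eq_main} satisfies $\mc P_\mu(u)=0$ by \cite[Theorem 3]{MS}. In view of Remark \ref{rem_sol}, the least energy solutions are then exactly the Pohozaev minima, and Theorem \ref{th_choq} applies.
\end{proof}

\end{document}
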